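\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{statement}{Proposition}

\def\ve{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Prob{\operatorname{Prob}}

\title{Splitting entropy and $K$-automorphisms\\ without smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the smooth realization problem has a negative answer for
$K$-automorphisms. For every $h\in(0,\infty)$ there is a
$K$-automorphism of entropy $h$ that is not isomorphic to, and is not even
a factor of, any $C^{1+\alpha}$ diffeomorphism of a compact manifold with an
absolutely continuous invariant probability measure. There is also an ergodic
automorphism of zero entropy with this property (Theorem~3). The obstruction
is a variant of the scaled entropy of Vershik and Gorbulsky. It measures the
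information needed to make the past and the future independent, up to
$\ve$ in the Kantorovich metric. For diffeomorphisms, its normalized values at
dyadic times form a sequence in $\ell^9$ (Theorem~1). For certain processes
built from orthogonal vectors over the field of two elements, they belong to no
$\ell^p$ with $p<\infty$ (Theorem~2).
\end{abstract}

\tableofcontents

\section{Introduction: smooth models; $K$-automorphisms; obstructions}

Let us first fix the terminology. An {\it automorphism} is an invertible
measure-preserving transformation $T$ of a Lebesgue probability space. A finite
measurable partition $\gamma$, regarded as a map to a finite alphabet,
generates the stationary process $X_t=\gamma\circ T^t$, $t\in\mathbb Z$. An
automorphism is a {\it factor} of another one if it is its image under a
measure-preserving map that intertwines the two transformations. A
{\it $K$-automorphism} is a nontrivial automorphism all of whose nontrivial
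factors have positive entropy. The shift of a nonconstant process with a finite
alphabet has this property exactly when the infinite past
$\bigcap_n\sigma(X_t:t<-n)$ is trivial, and the product of two
$K$-automorphisms is again a $K$-automorphism (see \cite{R}).

By a {\it smooth system} we mean a pair $(f,\mu)$, where $f$ is a
diffeomorphism of class $C^{1+\alpha}$, for some $\alpha>0$, of a compact
manifold, and $\mu$ is an invariant probability measure that is absolutely
continuous with respect to the volume.\footnote{The dimension is arbitrary, and
the manifold may have a boundary or be nonorientable. The measure need not be
ergodic, and its density is only assumed to be integrable.} A {\it smooth
model} of an automorphism is a smooth system isomorphic to it. By
Kushnirenko's theorem \cite{Ku}, smooth systems have finite entropy. The smooth
realization problem, usually traced back to von Neumann, asks {\it whether
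there are any other restrictions}; see Katok's account in \cite[\S\,2]{H}. Both
the smoothness of the map and the condition on the measure matter. Lind and
Thouvenot \cite{LT} represented every ergodic automorphism of finite entropy by
a linear automorphism of the torus with some invariant measure, and also by a
homeomorphism of the torus with the Lebesgue measure.

For a long time the results on single automorphisms went in the positive
direction. The method of Anosov and Katok \cite{AK} realizes a very large
family of automorphisms of zero entropy (see \cite{FW}). All Bernoulli shifts
of finite entropy are realized by geodesic flows \cite{OW}. Smooth
$K$-automorphisms that are not Bernoulli were found by Katok \cite{Ka} and
exist in dimension four \cite{KRV}, and the isomorphism relation on smooth
$K$-automorphisms is not Borel \cite{GK}. Obstructions were known for actions
of $\mathbb Z^k$, $k\ge2$, where they come from the slow entropy of Katok and
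Thouvenot \cite{KT}. For $k=1$ that argument gives only Kushnirenko's theorem.

The closest earlier result is in the recent preprint \cite{OAI}. It gives an
ergodic automorphism of zero entropy that is not isomorphic to any $C^\infty$
diffeomorphism of a compact manifold preserving a strictly positive smooth
density.\footnote{We know this work only from its abstract, and so cannot say
how far the methods overlap. Nothing below depends on it.} This statement does
not cover finite smoothness, general absolutely continuous measures, or
factors. Nor does it cover $K$-automorphisms, which have no nontrivial factors
of zero entropy. In this paper we settle these four questions together. We
prove that {\it there are $K$-automorphisms of every finite positive entropy,
and ergodic automorphisms of zero entropy, that are not factors of any smooth
system} (Theorem~3).

Our starting point is the scaled entropy of Vershik and Gorbulsky \cite{V,VG}.
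They approximate a measure, in the Kantorovich metric, by a discrete measure of
the least possible entropy, and obtain an invariant by comparing this entropy
with a scaling function. We apply this idea to the joint distribution of $n$
past and $n$ future symbols of a process, and allow the atoms of the discrete
measure to be product measures instead of points. We call the result the {\it
splitting entropy} (\S\,2). Without the approximation it is a form of Wyner's
common information \cite{W}. Invariants that measure the dependence between
the past and the future in a way that is stable under Hamming errors were
considered by Vershik \cite{V} and Austin \cite{A1}, and approximation by
mixtures of product measures was studied in \cite{A2}.

The restriction we find concerns the number of time scales at which the
splitting entropy is large. At all but a few dyadic scales, the derivative of
a diffeomorphism grows almost without cancellation. At such a scale the volume
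decomposes into a small number of rectangles, on each of which the past and the
future are independent (\S\,3). This is a finite-time version of the local
product structure of Pesin theory \cite{P}. The linear algebra involved is that
of the avalanche principle of Goldstein and Schlag \cite{GS}, and the sides of
our rectangles are akin to the fake foliations of \cite{BW,DKR}.

On the other hand, consider a long sequence of pairwise orthogonal binary
vectors of still greater dimension. Orthogonality costs very little entropy.
Yet two adjacent pieces of the sequence can be made independent only by
revealing a fixed proportion of their bits, and this holds at as many scales as
we wish. Orthogonality was used in a similar way in \cite{CMRSV} to separate
common information from mutual information. In \S\,4 we place such sequences at
all levels of a hierarchical code, and obtain the $K$-property from the random
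spacers of Ornstein and Shields \cite{OS}.

\section{Kantorovich metric, mixtures of product measures, and splitting
entropy}

\subsection{The $\ve$-entropy of a measure}

Let $(\Omega,\rho)$ be a finite metric space. The {\it Kantorovich distance}
$k_\rho(\pi,\pi')$ between two probability measures on $\Omega$ is the least
value of $\mathbb E\rho(X,X')$ over all pairs of random points with
distributions $\pi$ and $\pi'$. In this paper $\Omega$ consists of words of a
given length, and $\rho$ is the proportion of places in which two words differ.
The letter $H$ denotes the binary entropy of a discrete measure or random
variable, and $\log$ is the binary logarithm.

In \cite{VG} the $\ve$-entropy of $\pi$ is defined as
$$
\inf\{H(\lambda)\mid k_\rho(\lambda,\pi)<\ve\},
$$
the infimum being taken over discrete measures $\lambda$. One may regard
$\lambda$ as a measure on the set of delta measures. It is then an element of
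the second floor of the tower of measures of \cite{VG}, and its barycenter is
being compared with $\pi$. In this form the definition makes sense for any
other class of elementary measures.

\subsection{The definition of splitting entropy}

Let $T$ be an automorphism and $\gamma$ a finite partition with alphabet
$\mathcal A$. Denote by $\pi_n$ the distribution on
$\mathcal A^n\times\mathcal A^n$ of the pair of words
$$
X^-=(X_{-n},\dots,X_{-1}),\qquad X^+=(X_0,\dots,X_{n-1}).
$$

\begin{definition}
The {\em splitting $\ve$-entropy} of $(T,\gamma)$ at time $n$ is the number
$$
S_\ve(n)=\inf\Bigl\{H(\lambda)\Bigm|
k_\rho\Bigl(\sum_w\lambda_w\,\nu_w^-\otimes\nu_w^+,\ \pi_n\Bigr)<\ve\Bigr\},
$$
where $\lambda=(\lambda_w)$ ranges over finite probability vectors and
$\nu_w^\pm$ over probability measures on $\mathcal A^n$.
\end{definition}

Thus we may change a proportion $\ve$ of the symbols, and we look for a random
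variable $W$ of small entropy given which the two changed words are
independent. Taking $W=X^-$ shows that $S_\ve(n)\le n\log|\mathcal A|$. We
therefore use the scaling function $n$. In place of the upper limit of the
normalized entropies, we keep their whole sequence.

\begin{definition}
The {\em scaled splitting entropies} of $(T,\gamma)$ are the numbers
$$
s_j(\ve)=2^{-j}S_\ve(2^j),\qquad j=1,2,\dots.
$$
For $0<p<\infty$, the automorphism $T$ is {\em $p$-summable} if
$\sum_js_j(\ve)^p<\infty$ for every finite partition $\gamma$ and every
$\ve>0$.
\end{definition}

A partition of a factor and its preimage generate processes with the same
distribution. This gives the following.

\begin{statement}
The property of being $p$-summable is a metric invariant, and it is inherited
by factors.
\end{statement}

\section{The splitting entropy of smooth systems}

\subsection{The summability theorem}

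\begin{theorem}
Every smooth system is $9$-summable.
\end{theorem}

We have not tried to optimize the exponent. The theorem follows from an
estimate on the number of exceptional scales.

\begin{statement}
Let $(f,\mu)$ be a smooth system. There is a constant $C_1$ with the following
property. For every finite partition $\gamma$, every $\ve>0$, and every
sufficiently large power of two $K$, the inequality $s_j(\ve)>C_1/K$ holds for
at most $C_1K^8$ values of $j$.
\end{statement}

Indeed, the terms with $C_1/(2K)<s_j(\ve)\le C_1/K$ then contribute $O(1/K)$ to
the sum of ninth powers. These bounds are summable over the powers of two, and
only finitely many nonzero terms are left over. The rest of this section is the
proof of Proposition~2.

Let $M$ be the manifold and $d$ its dimension. We fix a Riemannian metric
(extended across the boundary, if there is one) and compare tangent spaces at
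nearby points by parallel transport. By the chain rule there is $B\ge1$ such
that, for all $m\ge1$, the maps $f^{\pm m}$ are $e^{Bm}$-Lipschitz and
\begin{equation}\label{holder}
\|Df^{\pm m}(z)-Df^{\pm m}(z')\|\le e^{Bm}\dist(z,z')^\alpha
\quad\text{if }\dist(z,z')\le e^{-2Bm}.
\end{equation}
From now on $K$ and $m$ are powers of two, $K$ is large, and
$$
m\ge K^4,\qquad n=Km,\qquad \tau=e^{m/K^2}.
$$
For a point $x$ we write $x_j=f^{jm}x$. The constants in $O(\cdot)$ do not
depend on $K$, $m$, $\gamma$, or $\ve$. The symbol $o(1)$ denotes a quantity
that tends to zero as $K\to\infty$, uniformly in $m$. We will show that
$S_\ve(n)=O(m)$ for all but $O(K^8)$ values of $m$. This suffices, since there
are only $O(\log K)$ powers of two below $K^4$.

\subsection{Regular scales and a linear boundary value problem}

Put $A_j=Df^m(x_j)$. We call the point $x$ {\it regular} if for all $|j|\le K$
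and $1\le l\le d$ the exterior powers of these operators satisfy
\begin{equation}\label{reg1}
\bigl|\ln\|{\wedge^l}A_j\|-\ln\|{\wedge^l}A_{j-1}\|\bigr|\le m/K^3,
\end{equation}
\begin{equation}\label{reg2}
\|{\wedge^l}(A_jA_{j-1})\|\ge
e^{-m/K^3}\|{\wedge^l}A_j\|\,\|{\wedge^l}A_{j-1}\|.
\end{equation}

\begin{lemma}
For all but $O(K^8)$ values of $m$, the regular points form a set of
$\mu$-measure $1-O(1/K)$.
\end{lemma}

\begin{proof}
The functions $\phi_{l,m}=m^{-1}\ln\|{\wedge^l}Df^m\|+dB$ take values in
$[0,2dB]$, and
$$
\phi_{l,2m}\le\psi_{l,m}:=\tfrac12(\phi_{l,m}+\phi_{l,m}\circ f^m).
$$
Let $I(m)=\sum_l\int\phi_{l,m}^2\,d\mu$. By the invariance of $\mu$ and the
inequality $a^2-b^2\ge(a-b)^2$ for $a\ge b\ge0$,
$$
I(m)-I(2m)\ge\sum_l\int\Bigl(\tfrac14(\phi_{l,m}-\phi_{l,m}\circ f^m)^2
+(\psi_{l,m}-\phi_{l,2m})^2\Bigr)d\mu .
$$
The left-hand sides, summed over the powers of two, give at most $I(1)$. Hence
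all but $O(K^8)$ of them are less than $K^{-8}$. For such $m$, Chebyshev's
inequality shows that each of the $O(K)$ conditions (\ref{reg1}), (\ref{reg2})
fails on a set of measure $O(K^{-2})$.
\end{proof}

We fix a value of $m$ as in Lemma~1. The next lemma describes the linear
situation that we will find along regular orbits.

\begin{lemma}
Let $E_0,\dots,E_K$ be Euclidean spaces of dimension $d$ and
$A_j:E_j\to E_{j+1}$ invertible operators. Let $P_j:E_j\to\mathbb R^u$ and
$Q_j:E_j\to\mathbb R^{d-u}$ be operators of norm at most $2$. Suppose that for
some $\chi\in[e^{-m/K},e^{m/K}]$ and all $v\in E_j$,
\begin{equation}\label{split}
\begin{gathered}
|P_jv|\le\chi^{-1}\tau^{-2}|A_jv|,\qquad
|Q_{j+1}A_jv|\le\chi\tau^{-2}|v|\qquad(0\le j<K),\\
|v|\le\tau\bigl(|P_jv|+|Q_jv|\bigr)\qquad(0\le j\le K).
\end{gathered}
\end{equation}
Then the operator
$$
\mathcal L(v_0,\dots,v_K)=
\bigl(Q_0v_0,\ (v_{j+1}-A_jv_j)_{0\le j<K},\ P_Kv_K\bigr)
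$$
is invertible, and $\|\mathcal L^{-1}\|\le e^{3m}$ when a tuple is normed by
its longest component. Moreover, if $v_{j+1}=A_jv_j$ for all $j$ and
$P_Kv_K=0$, then
\begin{equation}\label{slope}
|P_0v_0|\le2\tau^{-1}|Q_0v_0|,\qquad \max_j|v_j|\le e^{2m}|Q_0v_0|.
\end{equation}
\end{lemma}

\begin{proof}
Put $\omega=\max_j\chi^{-j}|v_j|$ and $g=e^m\max_j|v_{j+1}-A_jv_j|$. The first
line of (\ref{split}) gives
$$
\chi^{-j}|P_jv_j|\le\tau^{-2}(\omega+g)\quad(j<K),\qquad
\chi^{-j}|Q_jv_j|\le\tau^{-2}\omega+2g\quad(j>0).
$$
By the second line,
$\omega\le\tau\bigl(2\tau^{-2}\omega+3g+|Q_0v_0|+e^m|P_Kv_K|\bigr)$. Since
$\tau\ge4$, it follows that
$$
\omega\le2\tau\bigl(3g+|Q_0v_0|+e^m|P_Kv_K|\bigr).
$$
Now $|v_j|\le e^m\omega$ and $10\tau\le e^m$, and $\mathcal L$ acts between
spaces of the same dimension. This proves the first assertion. If $g=0$ and
$P_Kv_K=0$, then $\omega\le2\tau|Q_0v_0|$ and $|P_0v_0|\le\tau^{-2}\omega$,
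which gives (\ref{slope}).
\end{proof}

Conditions (\ref{split}) are preserved when time is reversed, provided that we
interchange $P$ and $Q$ and replace $\chi$ by $\chi^{-1}$. So every statement
below about the future has a counterpart for the past.

\subsection{The construction of rectangles}

Let $r=e^{-Cm}$, where $C$ is a large constant depending only on $B$ and
$\alpha$. The open simplices of a smooth triangulation of $M$ are disjoint
coordinate domains of full volume. In each of them draw the grid of step $r$,
and call a cell of this grid a {\it cube} if its closure lies in the domain.
There are $O(r^{-d})$ cubes, and they cover $M$ up to volume $o(1)$.

Write $\sigma_1\ge\dots\ge\sigma_d$ for the singular values of an operator,
with $\sigma_0=\infty$ and $\sigma_{d+1}=0$. Given a cube $Z$, consider the
singular values of $Df^m$ at its center. Divide $[0,m/K]$ into $d+1$ equal
intervals, choose one whose interior contains none of the numbers
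$\ln\sigma_l$, and let $\ln\chi(Z)$ be its midpoint. Let $u(Z)$ be the number
of singular values greater than $\chi(Z)$. The cases $u=0$ and $u=d$ are
allowed.

We call a regular point $x$ {\it admissible} if $x_{-K}$, $x_0$, $x_K$ lie in
cubes $Z_-$, $Z_0$, $Z_+$, at distance at least $re^{-m}$ from their
boundaries. Since $\mu$ is invariant and absolutely continuous, the admissible
points have measure $1-o(1)$. For such a point put $u=u(Z_0)$ and
$\chi=\chi(Z_0)$.

Let $P(z)$ be the orthogonal projection of $T_zM$ onto the span of the $u$
singular directions most expanded by $Df^m(z)$. Let $Q(z)$ be the orthogonal
projection onto the span of the $d-u$ singular directions most expanded by
$Df^{-m}(z)$. We identify their ranges isometrically with $\mathbb R^u$ and
$\mathbb R^{d-u}$. For $0<|j|<K$ put $P_j=P(x_j)$ and $Q_j=Q(x_j)$, and extend
these operators to nearby points by parallel transport. For $j=-K,0,K$ take
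instead the values of $P$ and $Q$ at the center of the corresponding cube, and
extend them as constant operators in the coordinates of that cube. For these
three values of $j$, the operators depend only on the triple $(Z_-,Z_0,Z_+)$.

The {\it forward tube} of $x$ is the set of points $z$ such that
$\dist(z_j,x_j)<re^{-2m}$ for $0\le j\le K$. The {\it backward tube} is defined
in the same way with $-K\le j\le0$.

\begin{lemma}
For an admissible point $x$ the operators $P_j,Q_j$ are well defined. For every
$z$ in the forward tube of $x$, they satisfy {\rm(\ref{split})} together with
the operators $Df^m(z_j)$. The time-reversed statement holds in the backward
tube.
\end{lemma}

\begin{proof}
First consider the orbit of $x$ itself, with the projections $P(x_j)$, $Q(x_j)$
for all $|j|\le K$. By (\ref{reg1}), the numbers $\ln\sigma_l(A_j)$,
$-K-1\le j\le K$, differ from $\ln\sigma_l(A_0)$ by at most $4m/K^2$. By
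(\ref{holder}), the latter differ by $o(1)$ from their values at the center of
$Z_0$. The interval chosen above has length $m/((d+1)K)$. Hence, for large $K$,
$$
\sigma_u(A_j)\ge\chi\tau^3,\qquad \sigma_{u+1}(A_j)\le\chi\tau^{-3}.
$$
This gives the first line of (\ref{split}) with $\tau^{-3}$ in place of
$\tau^{-2}$.

The second line is trivial if $u=0$ or $u=d$. Otherwise, the operator
${\wedge^u}A_j/\|{\wedge^u}A_j\|$ is within $\tau^{-6}$ of its leading part of
rank one, and the same is true for $A_{j-1}$. The norm of the product of these
two leading parts is the absolute value of the determinant of $P(x_j)$
restricted to $\ker Q(x_j)$. By (\ref{reg2}), it is at least
$e^{-m/K^3}-3\tau^{-6}\ge4/\tau$. Since $P(x_j)$ does not increase lengths, we
get $|P(x_j)v|\ge4|v|/\tau$ on $\ker Q(x_j)$. Therefore, for every $v$,
$$
|v|\le\tfrac\tau4\bigl(|P(x_j)v|+|Q(x_j)v|\bigr)+|Q(x_j)v|
\le\tfrac\tau2\bigl(|P(x_j)v|+|Q(x_j)v|\bigr).
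$$

Now pass to $z$ and to the operators $P_j,Q_j$. The projections $P$ and $Q$ are
spectral projections of operators $A^*A$ and $AA^*$ across a gap of length at
least $1$. So by (\ref{holder}) they are defined at the centers of the three
cubes, and all the operators involved change by $O(e^{5Bm}r^\alpha)$. We have
$\|A_j^{\pm1}\|\le e^{Bm}$ and $1\le\chi,\tau\le e^m$, and each of the three
inequalities was proved with a factor of at least $2$ to spare. Hence they
survive this change if $C$ is large.
\end{proof}

In particular, $(a,b)=(P_0z,Q_0z)$ are linear coordinates on $Z_0$, and they
depend only on $Z_0$. In these coordinates draw the grid of step
$\theta=re^{-5m}$. Its closed cells, which have the form
$U\times V\subset\mathbb R^u\times\mathbb R^{d-u}$, will be called {\it boxes}.
A box has diameter $O(\tau\theta)$, so the box of an admissible point lies in
$Z_0$. Its volume is at least a constant times $\theta^d$.

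We call an admissible point {\it good} if its distance from the boundary of its
box, in the coordinates $(a,b)$, is at least $\theta\tau^{-1/2}$. This
condition excludes a set of volume $o(1)$. Hence there is a compact set $G$ of
good points with $\mu(G)=1-o(1)$. The {\it label} $w$ of a good point consists
of its three cubes and its box. The number of labels is $e^{O(m)}$.

Each label determines two maps, written in the coordinates of $Z_+$ and $Z_-$:
$$
F^+(z)=P_K(f^nz)\in\mathbb R^u,\qquad
F^-(z)=Q_{-K}(f^{-n}z)\in\mathbb R^{d-u}.
$$

\begin{lemma}
Let $x$ be a good point with box $U\times V$. The level set of $F^+$ through
$x$ contains the graph of a $C^1$ map $\varphi:V\to U$ with
$\|D\varphi\|\le2/\tau$. This graph passes through $x$ and lies in the forward
tube of $x$. On it the matrix $\partial_aF^+$ is invertible, and
$|\det\partial_aF^+|$ is constant up to a factor $1+o(1)$. The same holds for
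$F^-$ and the backward tube, with $a$ and $b$ interchanged.
\end{lemma}

\begin{proof}
For $z$ in the forward tube we have $f^nz\in Z_+$, and $DF^+(z)$ is the product
of $P_K$ and the operators $Df^m(z_j)$. Let $\mathcal L(z)$ be the
corresponding operator from Lemma~2. The change of variables from $(v_j)$ to
$v_0$ and the differences $v_{j+1}-Df^m(z_j)v_j$ has determinant one. Hence
$$
|\det\mathcal L(z)|=|\det(Q_0,DF^+(z))|
=|\det\partial_aF^+(z)|\cdot|\det(P_0,Q_0)|.
$$
So $\partial_aF^+$ is invertible in the tube. The last factor, computed in the
Riemannian metric at $z$, is constant up to a factor $1+O(r)$. Further,
$\|\mathcal L(z)-\mathcal L(x)\|=O(e^{Bm}r^\alpha)$ and
$\|\mathcal L(x)^{-1}\|\le e^{3m}$, and these operators have size $(K+1)d$.
Thus, for large $C$,
$$
\det\mathcal L(z)/\det\mathcal L(x)=1+O\bigl(Ke^{(B+3)m}r^\alpha\bigr)=1+o(1).
$$

By the implicit function theorem, the level sets of $F^+$ in the tube are
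locally graphs over $b$, and their tangent vectors satisfy (\ref{slope}). Lift
to the level set of $x$ the segments in $V$ that start at the $b$-coordinate of
$x$. As long as a lift stays in the tube, its $a$-coordinate moves by
$O(\theta/\tau)$, and each of its images under $f^{jm}$, $0\le j\le K$, has
length $O(e^{2m}\theta)=O(re^{-3m})$. So the lift cannot approach the boundary
of the tube, and its $a$-coordinate cannot reach the boundary of $U$. Hence all
the segments can be lifted, and the lifts form the required graph.
\end{proof}

We call the two graphs from Lemma~4 the {\it vertical} and the {\it horizontal
disc} of $x$. Fix a label $w$, and let $(a_0,b_0)$ be the center of its box.
Consider the discs of all points of $G$ with this label. Two vertical discs
that meet must coincide, because the set where the two graphs agree is open and
closed in $V$. The same holds for horizontal discs. Parametrize the vertical
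discs by their points $(a,b_0)$ and the horizontal discs by their points
$(a_0,b)$. Let $U_w\subset U$ and $V_w\subset V$ be the resulting compact sets
of parameters.

By the contraction principle, each vertical disc meets each horizontal disc in
exactly one point. We obtain a bijection $\Psi_w:U_w\times V_w\to\Pi_w$ onto a
subset $\Pi_w$ of the box, which we call a {\it rectangle}.

\begin{lemma}
The rectangles cover $G$ and are disjoint up to sets of volume zero. The
restriction of the volume to $\Pi_w$ coincides, up to a factor $1+o(1)$, with a
constant multiple of the image under $\Psi_w$ of the Lebesgue measure on
$U_w\times V_w$.
\end{lemma}

\begin{proof}
A point of $G$ is the intersection of its own two discs. A point $z\in\Pi_w$
lies in the box of $w$ and satisfies $f^{\pm n}z\in Z_\pm$. So it determines
$w$ unless it is on the boundary of a box.

Near a point of $\Pi_w$, the inverse of $\Psi_w$ is the restriction of the
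$C^1$ map $z\mapsto(a^*(z),b^*(z))$ defined implicitly by
$$
F^+(a^*(z),b_0)=F^+(z),\qquad F^-(a_0,b^*(z))=F^-(z).
$$
Indeed, the level sets of $F^\pm$ close to a disc are again graphs over the
whole of $V$ or $U$, and such a graph is determined by any one of its points.
If $\varphi$ defines the vertical disc through $z\in\Pi_w$, then
$$
Da^*(z)=\partial_aF^+(a^*,b_0)^{-1}\,\partial_aF^+(z)\cdot
(\mathrm{Id},\,-D\varphi),
$$
and there is a similar formula for $Db^*$. By Lemma~4, the Jacobian of
$(a^*,b^*)$ with respect to $(a,b)$ has absolute value $1+o(1)$ on $\Pi_w$.
Finally, the density of the volume in the coordinates $(a,b)$ is constant up to
a factor $1+O(r)$.
\end{proof}

\begin{proof}[Proof of Proposition~2]
Replace the density of $\mu$ by its average on each cube, and by zero outside
the cubes. This changes the density by $o(1)$ in $L^1$. Together with Lemma~5
and the estimate $\mu(G)=1-o(1)$, this shows that $\mu$ is within $o(1)$, in
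total variation, of a probability measure $\tilde\mu$ of the following form. We
choose a label $w$ according to some probability vector $\lambda$, then choose
$a\in U_w$ and $b\in V_w$ uniformly and independently, and put
$z=\Psi_w(a,b)$.

Let $\gamma'$ be a partition whose elements have boundaries of measure zero and
such that $\mu\{\gamma\ne\gamma'\}<\ve/2$. Define two words by
$$
X'_t=\gamma'\bigl(f^t(a_0,b)\bigr)\quad(-n\le t<0),\qquad
X'_t=\gamma'\bigl(f^t(a,b_0)\bigr)\quad(0\le t<n).
$$
They are independent given $w$. The points $z$ and $(a,b_0)$ lie in a common
forward tube, so their images under $f^t$, $0\le t<n$, are at distance at most
$e^{Bm}r=o(1)$. The same holds for $z$ and $(a_0,b)$ when $-n\le t<0$. Hence
$X'_t=\gamma(f^tz)$ unless $f^tz$ lies in $\{\gamma\ne\gamma'\}$ or within
distance $o(1)$ of the boundaries of the elements of $\gamma'$.

Since $\mu$ is invariant and $\tilde\mu$ is close to $\mu$, this exception has
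probability at most $\ve/2+o(1)$ for each $t$. So the distribution of $X'$ is at
Kantorovich distance less than $\ve$ from $\pi_n$ when $K$ is large. Thus
$S_\ve(n)\le H(\lambda)=O(m)=O(n/K)$.
\end{proof}

\section{Automorphisms without smooth models}

\subsection{Orthogonal frames and hierarchical blocks}

We construct inductively integers $N_i\ge i$ and $L_i$, and random words of
length $L_i$, called {\it $i$-blocks}. Put $\eta_i=2^{-i-3}$ and $D_i=100N_i$.
Let $\mathcal V_i$ be the set of nonzero vectors in the space
$\mathbb F_2^{D_i}$, which we endow with a nondegenerate alternating bilinear
form $\langle\cdot,\cdot\rangle$. Every $i$-block will have a {\it type}
$y\in\mathcal V_i$.

A {\it frame} is an ordered $N_i$-tuple of linearly independent, pairwise
orthogonal vectors. When $j$ of its vectors have been chosen, the next one can
be chosen in exactly $2^{D_i-j}-2^j\ge2^{D_i-j-1}$ ways, and the definition is
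symmetric in the entries. Hence each entry of a uniformly distributed frame is
uniformly distributed in $\mathcal V_i$, and
\begin{equation}\label{frame}
\text{any $l$ entries have joint entropy at least }l(D_i-l)\ge0.99\,lD_i.
\end{equation}
A {\it list} is a word over $\mathcal V_i$ obtained by writing out all the
frames, each once, in some order. Denote its length by $\Lambda_i$. All letters
occur equally often in a list.

\begin{lemma}
There is $\kappa_i\in(0,1]$ such that for all sufficiently large $R$ one can
find $\lfloor2^{\kappa_iR}\rfloor$ words, each a concatenation of $R$ lists,
with the following property. If two subwords of the same length
$\ell\ge\eta_{i+1}R\Lambda_i/2$ are taken, at arbitrary positions, from two
different words of the family, then they agree in at most $\eta_i\ell$ places.
\end{lemma}

\begin{proof}
Choose all the lists uniformly and independently. Fix two words, two positions,
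and $\ell$, and condition on the second word. The number of agreements is a sum
of at most $R$ independent variables with values in $[0,\Lambda_i]$, and its
mean is $\ell/|\mathcal V_i|\le\eta_i\ell/2$. By Hoeffding's inequality, it
exceeds $\eta_i\ell$ with probability at most
$\exp(-\eta_i^2\eta_{i+1}^2R/8)$. There are at most
$2^{2\kappa_iR}(R\Lambda_i)^3$ choices to consider, so any sufficiently small
$\kappa_i$ will do.
\end{proof}

Let $N_1=1$, and let $L_1$ be arbitrary. The alphabet of our process is
$\mathcal V_1\cup\{*\}$. The $1$-block of type $y$ is the letter $y$ repeated
$L_1$ times.

Suppose that the $i$-blocks have been defined. For a large integer $R_i$ put
$$
N_{i+1}=\lfloor\kappa_iR_i/100\rfloor,\qquad J_i=i\Lambda_iL_i,\qquad
L_{i+1}=R_i\Lambda_iL_i+J_i.
$$
Assign to the vectors $y\in\mathcal V_{i+1}$ distinct words $c(y)$ from Lemma~6
with $R=R_i$. An $(i+1)$-block of type $y$ is a word
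$$
\underbrace{*\cdots*}_{s}\ B_1B_2\cdots B_{R_i\Lambda_i}\
\underbrace{*\cdots*}_{J_i-s},
$$
where $B_1,B_2,\dots$ are independent $i$-blocks whose types are the successive
letters of $c(y)$. We consider two versions of the construction. In the {\it
random version}, $s$ is uniform in $\{0,\dots,J_i-1\}$ and independent of
everything else. In the {\it deterministic version}, $s=0$. The $N_i$
consecutive $i$-blocks that correspond to one frame of $c(y)$ form a {\it run}.

Put $\delta_i=D_i/L_i$. As $R_i\to\infty$, the number $N_{i+1}$ tends to
infinity, while $\delta_{i+1}$ tends to the positive limit
$\kappa_i/(\Lambda_iL_i)$. So we can choose $R_i$ such that $N_{i+1}\ge i+1$
and
\begin{equation}\label{choice}
2(J_i+2L_i)\le\eta_i\eta_{i+1}L_{i+1},\qquad
\delta_{i+1}^{\,i+1}\log N_{i+1}\ge100.
\end{equation}
Note that $\delta_{i+1}\le1/L_i\to0$.

To obtain a stationary process, concatenate independent $j$-blocks of uniformly
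distributed types, and place the origin uniformly in one of them. Along with
the symbols $X_t$, record for each $i\le j$ the process $Y^{(i)}$, where
$Y^{(i)}_t$ is the type of the $i$-block that starts at $t$, or a blank if there
is none. Take a weak limit point of the joint distributions as $j\to\infty$.
The limit is stationary and has the following two properties, which pass to the
limit because they concern finite-dimensional distributions.

\smallskip
(a) Given $Y^{(i)}$, the $i$-blocks and their subblocks are filled in
independently according to the rule above, and all the other places carry the
symbol $*$.

(b) The origin is covered by an $i$-block with probability at least
$\prod_{j\ge i}(1-\eta_j)$, which tends to $1$ as $i\to\infty$.

\subsection{The absence of smooth models}

\begin{theorem}
In the random version, the shift of the process $X$ is a $K$-automorphism, and
its entropy tends to zero as $L_1\to\infty$. In the deterministic version, it
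is ergodic and has zero entropy. In both versions, for $\ve=10^{-3}$ and all
sufficiently large $i$,
\begin{equation}\label{lower}
S_\ve(n)\ge\delta_in/10\qquad\text{whenever }\ 3L_i\le n\le N_iL_i/1000.
\end{equation}
Consequently, neither automorphism is $p$-summable for any $p<\infty$.
\end{theorem}

The last assertion follows from (\ref{lower}). The ranges of $n$ for different
$i$ are disjoint, and the $i$th range contains at least $\log N_i-13$ powers of
two. By (\ref{choice}), for large $i$ it contributes at least $10^{-p}$ to
$\sum_js_j(\ve)^p$. The other assertions are proved in Sec.~4.3. We can now
state the main result.

\begin{theorem}
For every $h\in(0,\infty)$ there is a $K$-automorphism of entropy $h$ that is
not a factor of any $C^{1+\alpha}$ diffeomorphism, $\alpha>0$, of a compact
manifold with an absolutely continuous invariant probability measure. There is
also an ergodic automorphism of zero entropy with the same property. In
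particular, these automorphisms have no smooth models.
\end{theorem}

\begin{proof}
By Theorem~1 and Proposition~1, every factor of a smooth system is
$9$-summable. So neither of the automorphisms of Theorem~2 is such a factor,
and the same is true of all their extensions. To obtain entropy $h$, take the
random version with entropy less than $h$ and multiply it by a Bernoulli shift
of the complementary entropy.
\end{proof}

There is a similar conclusion for flows. The time-one map of the suspension
with roof $1$ over an automorphism has that automorphism as a factor. Hence the
suspensions over our examples are not factors of any $C^{1+\alpha}$ flow on a
compact manifold with an absolutely continuous invariant probability measure.

By \cite{LT}, Theorem~3 becomes false if singular measures are allowed, or if
diffeomorphisms are replaced by homeomorphisms. Our proof uses the H\"older
condition (\ref{holder}) in an essential way, and it does not decide the case of
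$C^1$ diffeomorphisms.

\subsection{The remaining estimates}

We first prove the assertions of Theorem~2 about entropy and mixing, and then
the lower bound (\ref{lower}).

\begin{proof}[Entropy, ergodicity, and the $K$-property]
The variable $Y_0^{(i)}$ is not blank with probability at most $1/L_i$. Hence
$$
H(Y^{(i)}_0)\le\delta_i+L_i^{-1}\log(eL_i).
$$
In the random version $X$ is a factor of $Y^{(1)}$, and in the deterministic
version it is a factor of every $Y^{(i)}$. This gives both statements about
entropy.

Let $E$ be the event that $X_0\dots X_{\ell-1}$ is a given word. Let $q_i$ be
the expected frequency of this word in an $i$-block of uniformly distributed
type. In the deterministic version, its frequency in every $(i+1)$-block is
$q_i+O(\eta_i+\ell/L_i)$. By (b), the limit of the ergodic averages of the
indicator of $E$ is therefore constant. This proves ergodicity.

In the random version, (a) gives
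$$
\Prob\bigl(E\mid Y^{(i+1)},\,(X_t)_{t<-L_{i+1}}\bigr)
=\Prob\bigl(E\mid Y^{(i+1)}\bigr).
$$
By (b) and (\ref{choice}), with probability tending to $1$ the origin lies in an
$(i+1)$-block, at distance more than $2J_i$ from its ends. Given such a value
of $Y^{(i+1)}$, average over the variable $s$ of this block. The position of
the origin in $B_1B_2\cdots$ is then uniform in an interval of length $J_i$,
and this interval contains the blocks of $i-1$ whole lists. So the conditional
probability above equals $q_i+O(1/i+\ell/L_i)$. It follows that the conditional
probability of $E$ given the infinite past of $X$ is a limit of constants in
$L^1$, and hence is constant. The same holds for all shifts of $E$. Thus the
infinite past is trivial.
\end{proof}

The next lemma shows that the types of blocks can be read in spite of errors.
The induction is of the kind used in \cite{OS,F}.

\begin{lemma}
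Two subwords of the same length $\ell\ge\eta_iL_i$, taken from $i$-blocks of
different types, differ in at least half of their places.
\end{lemma}

\begin{proof}
We show that they differ in a proportion at least
$c_i=1-4\sum_{j<i}\eta_j\ge1/2$. This is clear for $i=1$. Write two subwords of
$(i+1)$-blocks of different types, of length $\ell\ge\eta_{i+1}L_{i+1}$, one
above the other. Remove $J_i+L_i$ places at each end, and then fewer than $L_i$
further places at each end, so that the upper word consists of $k$ whole
$i$-blocks. By (\ref{choice}), $kL_i\ge(1-\eta_i)\ell$, and in particular
$k\ge\eta_{i+1}R_i\Lambda_i/2$.

Each of these $k$ blocks lies above the union of two consecutive $i$-blocks of
the lower word. Apply Lemma~6 to the two corresponding alignments. It shows
that all but $2\eta_ik$ of the upper blocks differ in type from both lower
blocks. For such a block, at most one of the two overlaps is shorter than
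$\eta_iL_i$, and the induction hypothesis applies to the longer overlaps. So the
proportion of differences is at least
$c_i(1-\eta_i)^2(1-2\eta_i)\ge c_i-4\eta_i$.
\end{proof}

We also need an entropy form of Lindsey's lemma on Hadamard matrices (compare
\cite{CG}). It says that independent vectors can be orthogonal with high
probability only at a large cost in entropy.

\begin{lemma}
If $\xi$ and $\zeta$ are independent random vectors in $\mathbb F_2^D$, and
$\langle\cdot,\cdot\rangle$ is a nondegenerate bilinear form, then
$$
H(\xi)+H(\zeta)\le1.6D+0.8D\Prob\bigl(\langle\xi,\zeta\rangle\ne0\bigr)+5.
$$
\end{lemma}

\begin{proof}
Call a value of $\xi$ {\it light} if its probability is at most $2^{-0.6D}$,
and let $\beta$ be the total probability of the light values. Define $\beta'$
in the same way for $\zeta$. There are at most $2^{0.6D}$ values that are not
light, so
$$
H(\xi)+H(\zeta)\le2+1.2D+0.4D(\beta+\beta').
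$$
The matrix $\bigl((-1)^{\langle x,y\rangle}\bigr)$ has orthogonal rows, and
hence has norm $2^{D/2}$. The light part of each distribution has $\ell^2$-norm
at most $2^{-0.3D}$. Therefore the integral of $(-1)^{\langle\xi,\zeta\rangle}$
over the event that both values are light is at most $2^{-0.1D}$. It follows
that
$$
2\Prob\bigl(\langle\xi,\zeta\rangle\ne0\bigr)\ge\beta\beta'-2^{-0.1D}
\ge\beta+\beta'-1-2^{-0.1D}.
$$
It remains to note that $0.4D\,2^{-0.1D}<3$.
\end{proof}

\begin{proof}[Proof of the bound {\rm(\ref{lower})}]
Write $L=L_i$ and $D=D_i$, and put $k=\lfloor n/L\rfloor\ge n/(2L)$. Take any
mixture allowed in Definition~1. On a common probability space we then have our
process, a random index $W$ with distribution $\lambda$, and words
$X'^{-},X'^{+}$ that are independent given $W$, such that
$$
\mathbb E\rho\bigl((X^-,X^+),(X'^{-},X'^{+})\bigr)<\ve .
$$
We must estimate $H(W)$ from below.

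{\it Decoding.} A {\it parsed word} is a subword of length $n$ of a
concatenation of $i$-blocks, together with its division into blocks and their
types. Its {\it type function} assigns to each place the type of the block
covering it. The block boundaries of two parsed words cut the $n$ places into at
most $2n/L+3\le3n/L$ intervals. Those shorter than $\eta_iL$ have total length
at most $3\eta_in$. Applying Lemma~7 to the others, we see that if two parsed
words are at distance $\Delta$, then their type functions differ in a
proportion at most $2\Delta+3\eta_i$ of the places.

For each of the words $X'^{\pm}$ separately, choose a nearest parsed word by a
fixed rule. Their type functions together form a function $y'(t)$,
$-n\le t<n$, whose two halves are independent given $W$.

Let $\mathcal E$ be the event that the interval $[-n,n)$ lies in a single run
of $i$-blocks of $X$. By (b) and the bound $n\le N_iL/1000$, its probability is
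at least $0.997$ for large $i$. On $\mathcal E$ the words $X^\pm$ are themselves
parsed words; let $y(t)$ be their type function. The parsed word chosen for
$X'^{\pm}$ is then within $2\rho(X^\pm,X'^{\pm})$ of $X^\pm$. Hence
$$
\frac1{2n}\sum_{t=-n}^{n-1}\Prob\bigl(\mathcal E,\ y'(t)\ne y(t)\bigr)
\le4\ve+3\eta_i.
$$
So there is $t_0\in\{0,\dots,L-1\}$ for which the average of these
probabilities over the $2k$ places $t_0+jL$, $-k\le j<k$, is at most
$8\ve+6\eta_i$.

Put $y'_j=y'(t_0+jL)$, and on $\mathcal E$ put $y_j=y(t_0+jL)$. All frames
occur equally often in each $(i+1)$-block. By stationarity, given $\mathcal E$
and the position of the origin in its run, the frame of this run is therefore
uniformly distributed. The vectors $y_j$ are $2k$ consecutive entries of this
frame. Outside $\mathcal E$, define the $y_j$ as $2k$ entries of an auxiliary
uniform frame. The $y_j$ are now always pairwise orthogonal, and their joint
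entropy is at least $1.98kD$ by (\ref{frame}). For large $i$,
\begin{equation}\label{errors}
\frac1{2k}\sum_{j=-k}^{k-1}\Prob(y'_j\ne y_j)\le8\ve+6\eta_i+0.003\le0.02.
\end{equation}

{\it Comparison of entropies.} Let $\mathbf y'=(y'_j)_{-k\le j<k}$. Fano's
inequality gives $H(y_j\mid y'_j)\le1+D\Prob(y'_j\ne y_j)$. So by
(\ref{errors}),
$$
H(\mathbf y')\ge1.98kD-2k-0.04kD=1.94kD-2k.
$$
On the other hand, for $0\le j<k$ the vectors $y'_{j-k}$ and $y'_j$ are
independent given $W$. They are orthogonal unless one of them is decoded
wrongly, so by (\ref{errors})
$$
\sum_{j=0}^{k-1}\Prob\bigl(\langle y'_{j-k},y'_j\rangle\ne0\bigr)\le0.04k.
$$
Apply Lemma~8 to each of these pairs and each value of $W$, and sum. We obtain
$$
H(\mathbf y'\mid W)\le\sum_{j=-k}^{k-1}H(y'_j\mid W)\le1.632kD+5k.
$$
Since $D\ge100$, it follows that
$$
H(W)\ge H(\mathbf y')-H(\mathbf y'\mid W)\ge0.308kD-7k\ge0.2kD
\ge\delta_in/10 .
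$$
This proves (\ref{lower}) and completes the proof of Theorem~2.
\end{proof}

\end{document}
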